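# Diffusion and conductance of disordered Lorentz gases in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** A charged particle moves in a weak constant magnetic field among hard discs with finite horizon. For stationary ergodic configurations of discs, at fixed density, we prove a quenched invariance principle. In a large container the limit is a Brownian motion with oblique reflection, whose direction does not depend on the microscopic shape of the wall. For arbitrary configurations we show that the flux transmitted between two reservoirs is comparable to the conductance of a resistor network. In particular, a Lorentz labyrinth built on bond percolation is subdiffusive at the threshold. All of these results come from one estimate, which uses neither periodicity nor time reversal symmetry.

## 1. Introduction

The Drude theory of magnetotransport assumes that a charge moving among fixed impurities diffuses. Deriving this from Newton's equations is a basic problem of non-equilibrium statistical mechanics. For the Lorentz gas there are three settings to consider:

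(i) periodic scatterers;

(ii) random scatterers in the low density limit;

(iii) random scatterers of fixed size and density.

Case (i) is treated in [BSC] without a field and in [CELS, Ch] with weak fields. Local perturbations and a reflecting wall, without a field, are treated in [DSV]. For case (ii) with a magnetic field, the kinetic equation was found in [BMHH] and justified in [NSS], and diffusive limits were obtained in [LT, NNS].

Case (iii) was studied numerically in [KS]. Lutsko and Tóth [LT] single out the invariance principle at fixed density, which they state for Poisson scatterers, as a major open problem. Even under a finite horizon assumption, the survey [DL] records no proof of diffusion beyond local perturbations of periodic arrays. Recurrence of aperiodic gases is also described as largely open in [CL]; see [Le] for the origin of that question.

We treat case (iii) for discs with finite horizon in a weak field. Theorem 1 gives convergence to a nondegenerate Brownian motion in almost every configuration. Theorem 2 concerns a container with specular walls. There the antisymmetric, or Hall, part of the diffusion matrix enters through the boundary condition. Theorem 3 compares the transmission of an arbitrary table with an electrical conductance. A correspondence with resistor networks underlies the physical theory of the localization transition in the Lorentz gas [HFF]. Corollary 5 proves such a correspondence for lattice labyrinths. Our assumptions exclude Poisson configurations and strong fields, and we do not decide when the Hall coefficient is nonzero.

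The main tool is Proposition 1. It bounds the local oscillation of a resolvent by the martingale increments obtained from conditioning on unstable curves. This replaces the ellipticity of a Dirichlet form, in the spirit of hypocoercivity [Vi]. Liouville measure carries no current, and this supplies a sector condition in the sense of [KLO] in place of reversibility.

Several other ingredients are borrowed. We use standard pairs [CD] with densities of bounded variation as in [LY], and we match nearby curves as in [DZ]. The separation of regular and grazing pieces near corners follows [DST]. The tail estimate in Appendix B is modelled on [SC]. We also use exponential weights [Da], hole filling [Wi] and stochastic two-scale limits [ZP].

Section 2 describes the billiards and Section 3 states the results. Proposition 1 is proved in Section 4, and the conductance estimates in Section 5. Section 6 homogenizes the resolvent. Sections 7 and 8 prove Theorems 1 and 2. Appendix A contains the geometric estimates, and Appendix B the local ergodicity argument.

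## 2. Preliminaries

### 2.1. Notation

Fix $\kappa\in(0,1/2)$. The field $b$ always satisfies $|b|\le b_0$, where $b_0=b_0(\kappa)>0$ is small. Positive constants $c,C$ may change from line to line. They depend only on $\kappa$ and on data fixed in the statement being proved.

### 2.2. Tables

Take a locally finite family of closed discs, and let $\mathcal Q$ be a union of components of its complement. A disc which borders $\mathcal Q$ and meets no other disc is a *scatterer*. The other discs form walls. The particle has position $q$ and unit velocity $v$. It obeys $\dot v=bv^\perp$ and is reflected specularly. We call $\mathcal Q$ a *table* if the following hold.

**(T1)** The radii lie in $[\kappa,1]$. Two discs are either at distance at least $\kappa$, or their circles cross with an angle in $[\kappa,\pi/2-\kappa]$ between the outer normals.

**(T2)** The distance from a crossing point of two circles to any third disc is at least the radius of that disc.

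**(T3)** Almost every trajectory in $\mathcal Q$ meets a scatterer in each time interval of length $1/\kappa$.

For a scatterer $a$, let $o_a$ be its center and $M_a$ the set of outgoing vectors on it. Let $T$ be the return map to $M=\bigsqcup M_a$, let $\tau$ be the return time, and put $Uf=f\circ T$. Liouville measure induces a $T$-invariant measure $\mu$. A *cell function* is a function that is constant on each $M_a$. An example is the center $o$.

Write $a\sim a'$ if the distance between the two scatterers inside $\mathcal Q$ is at most $3/\kappa$. Let $d$ be the resulting graph distance. A ball of radius $n\ge1$ has at most $Cn^2$ elements, and $T$ moves points only to neighboring scatterers. For a cell function $h$ set
$$|\nabla h|_a=\max_{a'\sim a}|h_{a'}-h_a|.$$

### 2.3. Unstable curves

For a point $o$, the quantities
$$I=(q-o)\times v-\tfrac b2|q-o|^2,\qquad \alpha=\arg\big(v-b(q-o)^\perp\big)$$
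are constant along flights. Let $o$ be the center of a disc of radius $r$, and let $\varphi$ be the angle of reflection. The reflection preserves $I=r\sin\varphi-br^2/2$ and adds $\psi(I)=2\arg(e^{i\varphi}-ibr)-\pi$ to $\alpha$. Put
$$\sigma(I)=\frac2{\psi'(I)}=\frac{(1-2bI)\,r\cos\varphi}{1-br\sin\varphi}.$$
For small $b$ this function is concave. In the outgoing coordinates $(\alpha,I)$, the set $M_a$ is an open annulus and $d\mu=d\alpha\,dI$.

The *cone* consists of the directions with slope in $[0,\sigma(I)]$. An *unstable curve* $W$ is a graph $I=w(\alpha)$ over an interval of length $|W|\le10$ such that
$$0\le w'\le\sigma(w),\qquad |w''|\le C_0 .$$
Here $C_0$ is a large constant. The class of such functions $w$ is convex and contains the constants.

A point is *singular* if its trajectory has a tangency or hits a corner, up to and including the next collision with a scatterer. The intervals into which singular points cut a curve are its *pieces*. Pieces for $T^n$ are defined in the same way.

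**Lemma 1.** *There is $\Lambda>1$ with the following properties.*

*(a) An unstable curve $W$ has at most $C$ pieces, and their images are unstable curves. In the bases $(1,w'),(0,1)$ of the curve and of its image,*
$$DT=\begin{pmatrix}J&J\gamma\\0&1/J\end{pmatrix},\qquad |J|\ge\Lambda,\quad|\gamma|\le C .$$

*(b) On each piece, the variations of $1/J$, $\gamma$ and $\tau$, and the length of the image, are at most $C|W|^c$.*

*(c) The singular set is closed. Through each singular point passes a $C^1$ curve of singular points. For every slope $w'$ in the cone, the tangent of this curve has the form $(0,1)-\gamma'(1,w')$ with $|\gamma'|\le C$.*

An *unstable measure* $\nu$ is a finite sum of signed measures $\rho_i(\alpha)\,d\alpha$ carried by unstable curves. Extend each $\rho_i$ by zero and set
$$|\nu|=\sum_i\|\rho_i\|_1,\qquad Z(\nu)=\sum_i\operatorname{Var}\rho_i .$$
Then $|\nu|\le5Z(\nu)$. We represent $T^n_*\nu$ using the images of the pieces.

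**Lemma 2.** *There is $N$ such that $Z(T_*\nu)\le CZ(\nu)$ and $Z(T^N_*\nu)\le\frac12Z(\nu)+C|\nu|$. Consequently, for some $\theta<1$,*
$$Z(T^n_*\nu)\le C\theta^nZ(\nu)+C|\nu| .$$

Two measures are *$\delta$-matched* if they have the same density and lie on unstable graphs $w,\tilde w$ over the same interval, with $|w-\tilde w|\le\delta\le1$.

**Lemma 3.** *If $\nu,\tilde\nu$ are $\delta$-matched, then $T_*\nu-T_*\tilde\nu=\nu_1-\tilde\nu_1+\eta$, where:*

- *$\nu_1$ is obtained by restricting each curve of $T_*\nu$ to one subinterval;*
- *$\tilde\nu_1$ is $\delta/\Lambda$-matched with $\nu_1$, curve by curve;*
- *$\eta$ is an unstable measure with $\eta(1)=0$, $|\eta|\le C\sqrt\delta\,Z(\nu)$ and $Z(\eta)\le CZ(\nu)$.*

These three lemmas are proved in Appendix A.

Let $\mathcal G_0$ be the partition of $M$ into the circles $I=\mathrm{const}$, cut at $\alpha=0$. Let $\mathcal G_m$ consist of the $T^m$-images of their pieces, and let $E_m$ be the corresponding conditional expectation. Then $T^{-1}\mathcal G_{m+1}$ refines $\mathcal G_m$. The last $m$ scatterers visited are $\mathcal G_m$-measurable.

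Let $Z_m(x)$ be the value of $Z$ for the conditional probability on the atom of $\mathcal G_m$ containing $x$. We claim that
$$\int_{M_a}Z_m\,d\mu\le C. \tag{1}$$
Indeed, put $Y_m=\sum_{a'}(2/3)^{d(a,a')/N}\int_{M_{a'}}Z_m\,d\mu$. Lemma 2 gives $Y_m\le C$ for $m<N$, and $Y_{m+N}\le\frac34Y_m+C$.

### 2.4. Invariant functions

**Lemma 4.** *Let $\mathcal Q$ be connected, and let $F$ be measurable with $UF=F$. Suppose that for every $a$ there are $n_j\to\infty$ and functions $h_j$ such that:*

- *$U^{n_j}h_j\to F$ and $U^{-n_j}h_j\to F$ in measure on $M_a$;*
- *$h_j$ is $L_j$-Lipschitz on each annulus reached from $M_a$ in $\pm n_j$ steps, where $n_j^2\Lambda^{-n_j}L_j\to0$.*

*Then $F$ is constant almost everywhere.*

The proof is in Appendix B.

## 3. Results

### 3.1. Diffusion

A *random gas* is a random table without walls whose law is invariant and ergodic under the translations of $\mathbb R^2$. For example, take a periodic array of disjoint discs such that every line meets the interior of a disc. Perturb the centers and radii by small i.i.d. amounts, and shift the array uniformly over a period cell. For small $\kappa$ and $b$ this is a random gas.

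**Theorem 1.** *For every random gas there is a deterministic matrix $\mathsf D$, with positive definite symmetric part, such that the following holds for almost every configuration. If $(q_0,v_0)$ has an absolutely continuous law, then $(L^{-1}q_{L^2t})_{t\ge0}$ converges weakly, as $L\to\infty$, to Brownian motion with covariance $\mathsf D+\mathsf D^{\mathsf T}$.*

Let $\Omega$ be a bounded smooth domain. *Containers* for a configuration are tables $\mathcal Q_L$, all with the constant $\kappa$, which lie within distance $o(L)$ of $L\Omega$ and agree with the configuration in $L\Omega$ outside a boundary layer of width $o(L)$.

**Theorem 2.** *The matrix $\mathsf D$ can be chosen so that the following also holds for almost every configuration, every $\Omega$ and all containers. Let $\rho\ge0$ be continuous on $\mathbb R^2$ with $\int_\Omega\rho=1$. Let $(q_0,v_0)$ have density proportional to $\rho(q/L)$ on $\mathcal Q_L\times S^1$. Then $(L^{-1}q_{L^2t})_{t\ge0}$ converges weakly to the reflected diffusion with initial density $\rho$ and generator*
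$$\operatorname{div}(\mathsf D\nabla u)\ \text{ in }\Omega,\qquad n\cdot\mathsf D\nabla u=0\ \text{ on }\partial\Omega .$$

Thus the direction of reflection is $\mathsf D^{\mathsf T}n$, where $n$ is the inner normal. See [SV] for such diffusions.

**Remark.** Walls can be built as follows, after decreasing $\kappa$. Along a smooth curve of bounded geometry, place discs of a small radius $r$ at spacings between $1.3r$ and $1.35r$. Remove the scatterers near the curve. Fill a neighborhood of the vacated region with a finely scaled periodic array of finite horizon, omitting those of its discs which come too close to the larger ones. By strict convexity, a flight of definite length contains an arc of definite length at a definite distance from the larger discs. Hence (T3) holds.

### 3.2. Conductance

Let $A_1$ be a finite set of scatterers and $A_0$ a disjoint cofinite set. Define
$$\Phi(A_1,A_0)=\mu\{x\text{ on }A_1:\ \text{the orbit of }x\text{ reaches }A_0\text{ before returning to }A_1\}.$$
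This is the steady current when $A_1$ emits particles at equilibrium and both sets absorb. Let
$$\operatorname{Cap}(A_1,A_0)=\min\Big\{\sum_{a\sim a'}(h_a-h_{a'})^2:\ h=1\text{ on }A_1,\ h=0\text{ on }A_0\Big\}.$$

**Theorem 3.** *For every table, $c\operatorname{Cap}(A_1,A_0)\le\Phi(A_1,A_0)\le C\operatorname{Cap}(A_1,A_0)$, with constants depending only on $\kappa$.*

**Corollary 4.** *In every table, almost every trajectory leaving a scatterer returns to it.*

A *labyrinth* measurably assigns to each bond configuration on $\mathbb Z^2$ a table and a map $a\mapsto x(a)$ from its scatterers onto $\mathbb Z^2$. For a fixed constant $K_0$ we require:

- $|x(a)-o_a|\le K_0$;
- if $a\sim a'$, then $x(a)$ and $x(a')$ are joined by an open path of length at most $K_0$;
- if $x(a)$ and $x(a')$ are equal or joined by an open bond, then $d(a,a')\le K_0$.

To obtain one, apply the remark to a smoothed $1/10$-neighborhood of the vertices and open bonds.

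**Corollary 5.** *(a) In a labyrinth, let $X_1\subset\mathbb Z^2$ be finite and let $X_0$ be a disjoint cofinite set. Then $\Phi(x^{-1}X_1,x^{-1}X_0)$ is comparable to the effective conductance of the open bonds between $X_1$ and $X_0$, uniformly over all configurations and sets.*

*(b) Let $P$ be critical bond percolation and $B_R=[-R,R]^2$. Condition $P\otimes\mathrm{Liouville}$ on the event that the last scatterer visited lies over a vertex of $B_R$ connected to $B_{3R}^c$. There is $\delta>0$ such that the probability of reaching a scatterer over $B_{3R}^c$ by time $t\ge1$ is at most $CtR^{-2-\delta}$.*

Part (b) is a mechanical analogue of Kesten's theorem for random walks [Ke].

### 3.3. The oscillation estimate

Let $z$ and $G$ be bounded cell functions with $z\ge0$ and $\sup z<1$. Let $f$ be the bounded solution of
$$f=z\,Uf+G. \tag{2}$$
Iterating (2) defines $f$ at all but countably many points of each unstable curve. Let $\bar f_a$ be its average over $M_a$, and put
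$$F_m=E_mf,\qquad d_m=UF_{m+1}-F_m,$$
$$\omega_a=|\nabla\bar f|_a+\sup\{|\nu(f-\bar f_a)|:\ \nu\text{ unstable in }M_a,\ Z(\nu)\le1\},$$
$$\omega^*_a=\sup_{a'}e^{-\beta d(a,a')}\omega_{a'} .$$
Here $\beta=\beta(\kappa)>0$ is small. We write $\|\cdot\|_a$ for the norm of $L^2(M_a)$.

**Proposition 1.** *There are $C,K$, depending only on $\kappa$, such that for all tables and all $z,G,a,m$,*
$$\|F_m-\bar f\|_a\le C\omega_a^*, \tag{3}$$
$$(\omega_a^*)^2\le C\sum_{k=0}^K\sum_{a'}e^{-2\beta d(a,a')}\|d_{m+k}\|_{a'}^2 . \tag{4}$$

## 4. Proof of Proposition 1

### 4.1. Regularity

For small $\delta$, define a smoothing operator on $M_a$ by
$$A_\delta h(\alpha,I)=\int h\big(\alpha+\delta s_1,\,(1-\delta)I+\delta s_2\big)\,\phi_0(s_1,s_2)\,ds_1\,ds_2 .$$
Here $\phi_0$ is a fixed smooth probability density, rescaled to have compact support in the product of $(-1,1)$ and the range of $I$.

By concavity of $\sigma$, the affine maps in this formula preserve the class of unstable curves. Moreover $A_\delta1=1$ and $\|A_\delta\|_{L^2\to L^2}\le1+\delta$. The kernel of $A_\delta$ is $C\delta^{-3}$-Lipschitz.

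**Lemma 5.** *For every unstable measure $\nu$ in $M_a$,*
$$|\nu(f-\bar f_a)|\le C\omega_a^*\,Z(\nu)^{1/4}|\nu|^{3/4}, \tag{5}$$
$$|\nu(f-\bar f_a)|\le C|\nu|\Big(1+\log^+\frac{Z(\nu)}{|\nu|}\Big)\sup_{a'}\omega_{a'}, \tag{6}$$
$$|\nu(f-A_\delta f)|\le C\omega_a^*\,\delta^{1/8}Z(\nu)^{1/2}|\nu|^{1/2}. \tag{7}$$

*Proof.* Apply Lemma 2 to horizontal circles. It shows that the average of $Uf$ over $M_a$ differs from $\bar f_a$ by at most $C\omega_a^*$. Averaging (2) therefore gives $|G-(1-z)\bar f|\le C\omega^*$. Hence
$$f-\bar f=z\,U(f-\bar f)+R,\qquad |R|\le C\omega^*.$$

Iterate this identity $n$ times, where $n\ge0$ is minimal with $\theta^nZ(\nu)\le|\nu|$. The accumulated factors $z$ are constant on pieces and at most one. Also $Z(T^n_*\nu)\le C|\nu|$. Thus
$$|\nu(f-\bar f_a)|\le C(n+1)\,|\nu|\max_{d(a,a')\le n}\omega^*_{a'} .$$
This proves (6). The maximum is at most $e^{\beta n}\omega_a^*$, so (5) follows if $\beta$ is small.

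Next let $\nu,\tilde\nu$ be $\delta$-matched. By (2),
$$(\nu-\tilde\nu)(f)=z_a\,(T_*\nu-T_*\tilde\nu)(f).$$
Apply Lemma 3 and repeat with the matched parts. Restriction to an interval does not increase the variation of a compactly supported density. So at every step the matched parts have total $Z$ at most $CZ(\nu)$.

The remainders created at step $k$ have zero integral. By (5), they contribute at most $Ce^{\beta k}\omega_a^*(\delta\Lambda^{-k})^{3/8}Z(\nu)$. The contribution of the matched parts tends to zero because $\sup z<1$. Summing over $k$ gives
$$|(\nu-\tilde\nu)(f)|\le C\omega^*_a\,\delta^{3/8}Z(\nu). \tag{8}$$

Finally, let $\tilde\nu$ be the image of $\nu$ under one of the affine maps defining $A_\delta$. Then $\nu$ and $\tilde\nu$ are $C\delta$-matched curve by curve, up to a remainder of mass at most $C\delta Z(\nu)$ and variation at most $CZ(\nu)$. By (5), the bound (8) still holds. We can also bound $(\nu-\tilde\nu)(f)$ directly by (5). The geometric mean of these two bounds, with weights $1/3$ and $2/3$, gives (7). ∎

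Apply (5) and (7) to the atoms of $\mathcal G_m$ and use (1). This proves (3), and also
$$\|E_m(f-A_\delta f)\|_a\le C\delta^{1/8}\omega_a^*. \tag{9}$$

### 4.2. Compactness

**Lemma 6.** *There is $K$ such that, for all tables and all $z,G,a,m$,*
$$\omega_a\le\tfrac12\omega_a^*+K\max\{\|d_{m+k}\|_{a'}:\ 0\le k\le K,\ d(a,a')\le K\}.$$

This implies (4). Indeed, take the weighted supremum defining $\omega^*$ on both sides. Since $(\omega^*)^*=\omega^*<\infty$, the first term can be absorbed.

*Proof.* Suppose that the inequality fails for $K=j$, for every $j$. All data, including $m$ and $b$, may depend on $j$. Subtracting a constant and rescaling preserves the form of (2). We may therefore assume
$$o_a=0,\qquad \bar f_a=0,\qquad \omega_a^*=1,\qquad \omega_a\ge\tfrac12 .$$
Moreover, $\|d_{m+k}\|_{a'}\to0$ whenever $k$ and $d(a,a')$ stay bounded.

Along a subsequence, the fields converge and the disc families converge locally. The limiting component which borders $a$ is a table. Indeed, (T1) and (T2) are closed conditions, and (T3) passes to nonsingular trajectories.

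Each scatterer of this component stays at bounded graph distance from $a$. Conversely, the neighbors of $a$ converge to scatterers of this component, since (T1) and (T2) prevent passages from closing. We identify corresponding annuli by affine changes of $I$.

Iterating (2) gives
$$f-F_m=\sum_{k\ge0}\Big(\prod_{i=0}^kU^iz\Big)\,U^k\big(d_{m+k}-E_{m+k}d_{m+k}\big).$$
The $k$th term has mean zero on each atom of $T^{-k}\mathcal G_{m+k}$. These atoms have diameter at most $C\Lambda^{-k}$. Hence, for Lipschitz $h$,
$$\Big|\int_{M_{a'}}h\,(f-F_m)\,d\mu\Big|\le C\operatorname{Lip}(h)\sum_k\Lambda^{-k}\sum_{d(a',a'')\le k}\|d_{m+k}\|_{a''}. \tag{10}$$
By (3), $\|d_{m+k}\|_{a''}\le C\omega^*_{a''}$. So the right side of (10) tends to zero by dominated convergence. In particular, for fixed $\delta$, we have $A_\delta(f-F_m)\to0$ uniformly on $M_{a'}$.

Put $\chi=F_m-\bar f_{a'}$ on $M_{a'}$. Since $\chi$ is $\mathcal G_m$-measurable, (9) gives
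$$\|\chi\|_{a'}^2=\int\chi\,(f-\bar f_{a'})\,d\mu=\int\chi\,A_\delta\chi\,d\mu+O\big(\delta^{1/8}(\omega^*_{a'})^2\big)+o(1).$$
As $\|A_\delta\|\le1+\delta$, it follows that
$$\|F_m-A_\delta F_m\|_{a'}\le C\delta^{1/16}\omega^*_{a'}+o(1). \tag{11}$$

The operator $A_\delta$ is compact. Thus a subsequence of $F_m$ converges in $L^2$, on every annulus, to a function $F$. The same argument applies to $F_{m+1}$, and (10) shows that the limit is the same. The return maps preserve measure and converge at nonsingular points, and $d_m\to0$. Therefore $UF=F$.

Fix $a'$, and put $h_n=A_\delta F$ with $\delta=\Lambda^{-n/4}$. By (11) and invariance,
$$\|F-U^{\pm n}h_n\|_{a'}\le C_{a'}\,n\,e^{\beta n}\Lambda^{-n/64}.$$
On the annuli involved, $\operatorname{Lip}(h_n)\le C_{a'}e^{\beta n}\Lambda^{3n/4}$ by (3). For small $\beta$, Lemma 4 shows that $F$ is constant. The normalization gives $F=0$.

Consequently $|\nabla\bar f|_a\to0$, and $A_\delta f\to0$ uniformly on $M_a$. By (7), $\limsup\omega_a\le C\delta^{1/8}$ for every small $\delta$. This contradicts $\omega_a\ge1/2$. ∎

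## 5. Proof of Theorem 3

### 5.1. A formula for the flux

For a cell function $h$, let $\hat h(q)$ be the average of the values $h_a$ with weights
$$\big(\operatorname{dist}_{\mathcal Q}(q,a)^{-1}-\kappa/2\big)_+ .$$
By (T3) the weights sum to at least $\kappa/2$. The normalized weights have bounded gradients, and $\hat h=h_a$ on the boundary of $a$. We set $\hat h=h_a$ inside $a$. Define
$$B(h,F)=\int h\,(F-UF)\,d\mu .$$

**Lemma 7.** *Let $h,H$ be cell functions, with $h$ finitely supported, and let $\chi$ be integrable on each annulus. Then*
$$B(h,H+\chi)=\int\Big[(Uh-h)\,U\chi+\int_0^\tau\big(UH-\hat H(q_t)\big)\,d\hat h(q_t)\Big]d\mu . \tag{12}$$
*In particular,*
$$|B(h,H+\chi)|\le C\sum_a|\nabla h|_a\big(|\nabla H|_a+\|\chi\|_{L^1(M_a)}\big). \tag{13}$$

*Proof.* Invariance gives $B(h,F)=\int(Uh-h)\,UF\,d\mu$, and $Uh-h=\int_0^\tau d\hat h(q_t)$. The extra term in (12) vanishes, because
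$$\int\!\!\int_0^\tau\hat H\,d\hat h\,d\mu=\int_{\mathcal Q}\int_{S^1}\hat H\,\nabla\hat h\cdot v\,dv\,dq=0 .$$
For trajectories arriving at $a$, the integrand in (12) involves $h$ and $H$ only through their differences between $a$ and its neighbors. This gives (13). ∎

For $m\ge1$ the function $h-U^{-1}h$ is $\mathcal G_m$-measurable. Hence $B(h,f)=B(h,F_m)$, and (3) yields
$$|B(h,f)|\le C\sum_a|\nabla h|_a\,\omega_a^* . \tag{14}$$

### 5.2. The comparison

In (2) take $G=\mathbf 1_{A_1}$, with $z=0$ on $A_0\cup A_1$ and $z=t<1$ elsewhere. Put
$$\Phi_t=\int\mathbf 1_{A_1}(1-Uf)\,d\mu .$$
The complement of $A_0$ has finite measure. So Poincaré's argument shows that almost every orbit from $A_1$ either returns to $A_1$ or reaches $A_0$. Hence $\Phi_t\to\Phi$ as $t\to1$.

Off $A_0\cup A_1$ we have $f-Uf\le0$ and $F_m\ge0$. Therefore
$$\|d_m\|_2^2-\|F_{m+1}\|_2^2+\|F_m\|_2^2=2\int F_m(f-Uf)\,d\mu\le2\Phi_t .$$
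Sum (4) over $a$ and take Cesàro averages in $m$. The bounded terms $\|F_m\|_2^2$ telescope, and we obtain $\sum_a(\omega^*_a)^2\le C\Phi_t$. Since $\bar f$ is admissible in the definition of capacity, $\operatorname{Cap}\le C\Phi_t$.

Conversely, let $h$ be a minimizer with $0\le h\le1$. Then $B(h,f)=\Phi_t+o(1)$ as $t\to1$. By (14), $\Phi\le C\sqrt{\operatorname{Cap}\cdot\Phi}$. This proves Theorem 3. ∎

### 5.3. Proofs of the corollaries

For Corollary 4, take $A_1=\{a\}$ and $A_0=\{a':|o_{a'}-o_a|>R\}$. A logarithmic test function gives $\operatorname{Cap}\le C/\log R$. Let $R\to\infty$.

For Corollary 5(a), transfer test functions by $x$ and by a right inverse of $x$. The Dirichlet sums change by bounded factors, so Theorem 3 applies.

For part (b), let $\pi_R$ be the probability that the origin is connected to distance $R$. The Russo–Seymour–Welsh estimates give $\pi_R\le C\pi_{2R}$ and $\pi_R\le CR^{-\delta}$; see [Gr].

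Only bonds on self-avoiding open paths from $B_R$ to $B_{3R}^c$ carry current. By the van den Berg–Kesten inequality, a bond in $B_{5R/2}\setminus B_{3R/2}$ has this property with probability at most $C\pi_R^2$. A test function with gradient $O(1/R)$, varying only in this annulus, now gives $\mathbb E\Phi\le C\pi_R^2$.

A trajectory that crosses by time $t$ passes through the set defining $\Phi$ at some time in $[-1/\kappa,t]$. Such trajectories have Liouville measure at most $(t+1/\kappa)\Phi$. The conditioning event has measure at least $cR^2\pi_R$. The quotient is at most $Ct\pi_RR^{-2}$. ∎

## 6. Homogenization

From now on $z=1/(1+s)$ is constant, with $0<s\le1$, and $G=(1-z)g$. Thus
$$f=(1-z)\sum_{k\ge0}z^kU^kg,\qquad f-Uf=s(g-f). \tag{15}$$

### 6.1. Energy estimates

**Lemma 8.** *Let $\vartheta$ be a bounded positive cell function with $\vartheta_{a'}\le e^\beta\vartheta_a$ for $a'\sim a$. Assume that $\vartheta$ is summable or that $g$ is finitely supported. Then*
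$$\sum\vartheta\big((\omega^*)^2+s\bar f^2\big)\le Cs\sum\vartheta g^2+C\sum|\nabla\vartheta|\,(|\bar f|+\omega^*)\,\omega^* . \tag{16}$$
*If also $|\nabla\vartheta|\le c\sqrt s\,\vartheta$, with $c$ small, then*
$$\sum\vartheta\big((\omega^*)^2+s\bar f^2\big)\le Cs\sum\vartheta g^2 . \tag{17}$$

*Proof.* We have $U(F_{m+1}^2)-F_m^2=d_m^2+2F_md_m$ and $E_md_m=s(F_m-g)$. Hence
$$\int\vartheta\big(d_m^2+2sF_m(F_m-g)\big)d\mu=-B(\vartheta,F_{m+1}^2)+\int\vartheta\,(F_{m+1}^2-F_m^2)\,d\mu .$$
All terms are finite under either assumption, and (13) extends to them by a cutoff.

On the left use $2F_m(F_m-g)\ge F_m^2-g^2$ and Jensen's inequality on each annulus. Bound $B$ by (3) and (13), with $H=\bar f^2$. Cesàro averaging in $m$, together with (4), gives (16). Under the last assumption, the final sum in (16) can be absorbed into the left side. ∎

### 6.2. The stationary problem

Fix a random gas. A *stationary* function is a translation covariant function of the configuration and of a scatterer, an oriented edge, or a point of $M$. Let $\langle\cdot\rangle$ denote its expected sum, or $\mu$-integral, per unit area. Stationarity gives $\langle U\chi\rangle=\langle\chi\rangle$.

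Write $(\nabla h)_{aa'}=h_{a'}-h_a$ and $\Delta=\nabla o$. Let $\mathcal P$ be the $L^2$ closure of the gradients of bounded stationary cell functions. Every $\zeta\in p\cdot\Delta+\mathcal P$ has zero sums around cycles. It is therefore the gradient of a cell function $H$.

The vector $p$ is determined by $\zeta$. Indeed, $\mathbb E\nabla\hat H$ is a continuous functional of $\zeta$ which vanishes on $\mathcal P$ and equals $p$ on $p\cdot\Delta$.

The *past* is the $\sigma$-algebra generated by the configuration and the scatterers of $T^{-k}x$, $k\ge0$. A pair $(\zeta,\chi)$ is a *solution with slope $p$* if:

- $\zeta=\nabla H\in p\cdot\Delta+\mathcal P$;
- $\chi$ is stationary, square integrable, past measurable, and has mean zero on each $M_a$;
- $\mathfrak m=U(H+\chi)-(H+\chi)$ has conditional mean zero given the past.

Let $\mathfrak B(\xi;\zeta,\chi)$ be the mean per unit area of the integrand in (12), with $\nabla h=\xi$ and $\nabla H=\zeta$. This is a bounded bilinear form. Define the *flux* $j$ by
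$$p'\cdot j=\mathfrak B(p'\cdot\Delta;\zeta,\chi),\qquad p'\in\mathbb R^2 .$$

**Lemma 9.** *Every nonzero solution satisfies $p\cdot j>0$. Every stationary $T$-invariant function in $L^2$ is constant.*

*Proof.* Let $h$ be a bounded stationary cell function. Apply (12) to $h$ times a slowly varying cutoff and divide by the area. In the limit,
$$\mathfrak B(\nabla h;\zeta,\chi)=-\langle h\,\mathfrak m\rangle=0 .$$
Hence $p\cdot j=\mathfrak B(\zeta;\zeta,\chi)$. Put $Y=UH-H$. Then
$$p\cdot j=\big\langle Y\,U\chi+\tfrac12Y^2\big\rangle=\tfrac12\langle\mathfrak m^2\rangle+\langle\chi\,\mathfrak m\rangle=\tfrac12\langle\mathfrak m^2\rangle .$$

Suppose that this vanishes. Then $F=H+\chi$ is invariant. Choose stationary functions $\chi_i$, uniformly Lipschitz on the annuli, with $\langle|\chi-\chi_i|^2\rangle\le2^{-i}$. Truncation followed by $A_\delta$ provides them. We have
$$F-U^{\pm n}(H+\chi_i)=U^{\pm n}(\chi-\chi_i).$$
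If $n_i$ grows fast enough, Lemma 4 therefore applies almost surely. So $F$ is constant, and $\chi=\zeta=0$.

The same argument with $H=0$, followed by ergodicity of the gas, proves the second assertion. ∎

In particular, a solution is determined by its slope. The slopes of solutions form a subspace $\mathcal S\subset\mathbb R^2$. On it, $j=\mathsf Ap$ for a linear map $\mathsf A$ with $p\cdot\mathsf Ap>0$ for $p\neq0$. Extend $\mathsf A$ to $\mathbb R^2$ so that this positivity is kept. We will see below that $\mathcal S=\mathbb R^2$. Set
$$\mathsf D=\mathsf A/\langle\tau\rangle,\qquad \bar\tau=\langle\tau\rangle/\langle\mathbf 1_M\rangle,\qquad \mathcal L=\bar\tau\operatorname{div}(\mathsf D\nabla\,\cdot\,).$$

### 6.3. Convergence of resolvents

Let $\varepsilon=1/L$. We treat containers and the whole gas together, putting $\Omega=\mathbb R^2$ in the latter case. A function $\phi$ on $\mathbb R^2$ also denotes the cell function $\phi(\varepsilon o_a)$. In (15) take $s=\varepsilon^2$ and $g\in C_c^\infty(\mathbb R^2)$.

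**Proposition 2.** *For almost every configuration, and all such $g$ and all containers,*
$$\varepsilon^2\sum_a|\bar f_a-u(\varepsilon o_a)|^2\to0 .$$
*Here $u$ solves $u-\mathcal Lu=g$ in $\Omega$ and $n\cdot\mathsf D\nabla u=0$ on $\partial\Omega$, and is extended continuously outside $\Omega$.*

*Proof.* By (17),
$$\sum_a(\omega_a^*)^2+\varepsilon^2\sum_a\bar f_a^2\le C. \tag{18}$$
Let $V$ be the interpolation of $\bar f$ from Section 5.1. The functions $V(\cdot/\varepsilon)$ are bounded. On each compact subset of $\Omega$ they are eventually bounded in $H^1$, by a constant independent of the subset. So a subsequence converges in $L^2_{\rm loc}(\Omega)$ to some $u\in H^1(\Omega)$.

Boundary layers are negligible because $f$ is bounded. When $\Omega=\mathbb R^2$, the tails are controlled by (17) with truncations of $\vartheta=e^{c\varepsilon|o|}$. It remains to identify $u$.

Choose countable dense families of antisymmetric stationary edge fields $\xi$, and of bounded stationary functions $\Psi$ of the configuration and a finite past. Include a dense subset of $\mathcal P^\perp$ and the countably many derived fields used below. Fix a configuration for which the spatial ergodic theorem holds for all these fields and their products.

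Let $\phi\in C_c^\infty(\Omega)$. Along a further subsequence there are $\zeta$ and a past measurable $\chi$, both in $L^2$, such that
$$\varepsilon\sum_{a\sim a'}\phi_a\,\xi_{aa'}(\nabla\bar f)_{aa'}\to\langle\xi\zeta\rangle,\qquad \varepsilon\int\phi\,\Psi\,(f-\bar f)\,d\mu\to\langle\Psi\chi\rangle . \tag{19}$$
Indeed, in the second expression we may replace $f$ by $F_m$ for large $m$. Then (3) and (18) show that both limits are bounded functionals on $L^2$.

We check that $(\zeta,\chi)$ is a solution with slope $p=\int\phi\nabla u$.

First, taking $\Psi$ to be a cell function shows that $\chi$ has mean zero on each annulus.

Second, (15) gives $\varepsilon\int\phi\Psi\,(Uf-f)\,d\mu=O(\varepsilon)$. The left side equals
$$\varepsilon\int\phi\Psi\,(U\bar f-\bar f)\,d\mu+\varepsilon\int\big(U^{-1}(\phi\Psi)-\phi\Psi\big)(f-\bar f)\,d\mu .$$
Since $U^{-1}\phi=\phi+O(\varepsilon)$, this tends to $\langle\Psi\,\mathfrak m\rangle$ by (3), (18) and (19). Hence $\langle\Psi\,\mathfrak m\rangle=0$.

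Third, let $\xi\perp\mathcal P$. Then $\sum_{a'}\xi_{aa'}=0$, and summation by parts gives
$$\varepsilon\sum\phi_a\,\xi_{aa'}(\nabla\bar f)_{aa'}=-\varepsilon\sum\bar f_{a'}\,\xi_{aa'}(\nabla\phi)_{aa'}\ \to\ -\int u\nabla\phi\cdot\langle\xi\Delta\rangle=p\cdot\langle\xi\Delta\rangle .$$
Thus $\zeta\in p\cdot\Delta+\mathcal P$, as claimed.

Now let $h\in C_c^\infty(\mathbb R^2)$. In (12), with $H=\bar f$, group the terms by the scatterer of arrival and expand $h$ to first order. This gives
$$B(h,f)=\varepsilon^2\sum_a\nabla h(\varepsilon o_a)\cdot j_a+O(\varepsilon),\qquad \varepsilon^2\sum_a|j_a|^2\le C .$$
Here $j_a$ is the local expression defining the flux, evaluated on $\varepsilon^{-1}(\nabla\bar f,\,f-\bar f)$. By (19) and the claim,
$$\varepsilon^2\sum_a\phi_a\,j_a\to\mathsf A\int\phi\nabla u\qquad\text{for every }\phi\in C_c^\infty(\Omega).$$
By Cauchy–Schwarz, a boundary layer of width $\delta L$ contributes $O(\sqrt\delta)$ to $B(h,f)$. Passing to the limit in $B(h,f)=\varepsilon^2\int h\,(g-f)\,d\mu$, we obtain
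$$\int_\Omega\nabla h\cdot\mathsf A\nabla u=\langle\mathbf 1_M\rangle\int_\Omega h\,(g-u). \tag{20}$$
This is the weak form of the stated problem. Its solution is unique by coercivity, and smooth up to the boundary by elliptic regularity. ∎

The proof also shows that $\nabla u\in\mathcal S$ almost everywhere. As $g$ varies, the solutions $u$ are dense in $L^2(\Omega)$. Therefore $\mathcal S=\mathbb R^2$, and $\mathsf D$ is determined by the bulk gas alone.

## 7. Proof of Theorem 1

Let $\Omega=\mathbb R^2$.

**Lemma 10.** *There is $\lambda>0$ such that $\sup_a\omega_a^*\le C\varepsilon^\lambda$. Moreover, $\sup_a|\bar f_a-u(\varepsilon o_a)|\to0$.*

*Proof.* Take an arbitrary point as the origin. For $r\ge r_0$, with $r_0$ large, put
$$\vartheta_r=\min(1,e^{1-|o|/r}),\qquad \mathcal E(r)=\sum\vartheta_r(\omega^*)^2 .$$
Then $|\nabla\vartheta_r|\le C\vartheta_r/r$, and this gradient vanishes for $|o|<2r/3$.

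The log-concave weight $\vartheta_r$ satisfies a Poincaré inequality with constant $Cr^2$. By extension across the disc, so does its restriction to $\{|q|>r/2\}$. Subtract from $f$ and $g$ the weighted mean of $V$ over this region. Then (16) gives
$$\mathcal E(r)\le C\varepsilon^2r^2+C\sum_{|o|>r/3}\vartheta_r(\omega^*)^2\le C\varepsilon^2r^2+C\big(\mathcal E(r)-\mathcal E(r/4)\big).$$
The last step uses $\vartheta_{r/4}\le e^{-1/3}\vartheta_r$ for $|o|>r/3$.

Hence $\mathcal E(r/4)\le(1-c)\mathcal E(r)+C\varepsilon^2r^2$. Starting from (18), we get $\mathcal E(r)\le C(\varepsilon r)^{2\lambda}$ for $r_0\le r\le1/\varepsilon$. This proves the first assertion.

Poincaré's inequality on dyadic balls now gives $|\bar f_a-\bar f_{a'}|\le C(\varepsilon|o_a-o_{a'}|)^\lambda$. Together with Proposition 2, this proves uniform convergence. ∎

The first collision has an absolutely continuous law on $M$. The atoms of $T^{-k}\mathcal G_k$ shrink to points. By approximation in total variation, we may therefore assume that its density is bounded, supported on finitely many annuli, and $T^{-k}\mathcal G_k$-measurable for some $k$.

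Put $X_n=\varepsilon\,U^no$ and $\xi_n=U^nF_n$. By (15), for $n\ge k$,
$$\mathbb E\big(\xi_{n+1}-\xi_n\mid T^{-n}\mathcal G_n\big)=\varepsilon^2\big(\xi_n-g(X_n)\big). \tag{21}$$
Lemma 2 gives $\mathbb P(U^nZ_n>\varepsilon^{-3})\le C\varepsilon^3$. By a union bound, (6) and Lemma 10, for each $t$,
$$\max_{n\le t\varepsilon^{-2}}|\xi_n-u(X_n)|\to0\quad\text{in probability}. \tag{22}$$

We use the perturbed test function theorem [EK, Chapter 4, §8] in the following form. Let $\mathcal L$ generate a Feller process on a compact space. Suppose that, for each $u$ in a core, there are uniformly bounded adapted processes which approximate $u(X)$ and whose uniformly bounded drifts approximate $\mathcal Lu(X)$. Suppose that both approximations hold in probability, uniformly on bounded time intervals. Then convergence of the initial laws implies convergence of the processes.

On the one-point compactification of $\mathbb R^2$, the constants and the functions $u=(1-\mathcal L)^{-1}g$ span a core. So (21) and (22) show that $X_{\lfloor t\varepsilon^{-2}\rfloor}$ converges to the Brownian motion generated by $\mathcal L$.

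By Lemma 9 and Birkhoff's theorem, $n^{-1}\sum_{i<n}U^i\tau\to\bar\tau$ almost everywhere, in almost every configuration. Changing time gives the generator $\operatorname{div}(\mathsf D\nabla\,\cdot\,)$. ∎

## 8. Proof of Theorem 2

The last collision with a scatterer before time zero has law $\varepsilon^2\rho_\varepsilon\,d\mu$, where
$$\rho_\varepsilon=c_\varepsilon\,\rho(\varepsilon o)\,\tau+o(1)$$
uniformly and $c_\varepsilon$ is bounded. Define $X_n$ and $\xi_n$ as before. By the ergodic theorem, the law of $X_0$ converges to the law with density $\rho$ on $\Omega$.

*Tightness.* Let $1\le n\le\varepsilon^{-2}$, and tile the plane by squares of side $\sqrt n$. For one square $Q$, apply (17) with $s=1/n$, $g=\mathbf 1_{\{o\in Q\}}$ and $\vartheta=e^{c\operatorname{dist}(o,Q)/\sqrt n}$. For every square $Q'$ this gives
$$\frac1n\sum_{k\le2n}\mu\big(o\in Q',\ U^ko\in Q\big)\le Cn\,e^{-c\operatorname{dist}(Q,Q')/\sqrt n}.$$
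At most $C\varepsilon^{-2}/n$ squares meet the container. Hence
$$\frac1n\sum_{k\le2n}\|U^ko-o\|_4^4\le C\varepsilon^{-2}n^2 .$$
By invariance, $\|U^no-o\|_4\le\|U^{n+k}o-o\|_4+\|U^ko-o\|_4$. Averaging over $k\le n$ yields
$$\mathbb E|X_{l+n}-X_l|^4\le C(\varepsilon^2n)^2\qquad\text{for all }l .$$
Kolmogorov's criterion gives tightness, with continuous limits.

*Identification.* By (3), (18) and Proposition 2, $\sup_n\mathbb E|\xi_n-u(X_n)|^2\to0$.

Fix $t_0>0$ and put $k=\lfloor t_0\varepsilon^{-2}\rfloor$. By Lemma 1(b), the oscillation of $\rho_\varepsilon$ on the atoms of $T^{-k}\mathcal G_k$ tends to zero. Thus (21) holds for $n\ge k$, after a change of the law which is $o(1)$ in total variation.

So for every limit process, $u(X_t)-\int_{t_0}^t\mathcal Lu(X_{t'})\,dt'$ is a martingale for $t\ge t_0$. Let $t_0\to0$. The functions $u$ form a core for the reflected diffusion. The martingale problem for a core of a Feller generator has a unique solution with given initial law [EK, Theorem 4.4.1]. This identifies the limit.

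*Change of time.* Put $R_k=|k^{-1}\sum_{i<k}U^i\tau-\bar\tau|$. For fixed $k$ this is a bounded local function, so $\varepsilon^2\int R_k\,d\mu\to|\Omega|\langle R_k\rangle$. Lemma 9 gives $\langle R_k\rangle\to0$. Split the orbit into blocks of length $k$ and use the invariance of $\mu$. This shows that
$$\varepsilon^2\sum_{i<t\varepsilon^{-2}}U^i\tau\to\bar\tau t$$
in probability, locally uniformly in $t$. ∎

**Remark.** Reversing time exchanges $b$ and $-b$, and replaces $T$ by a conjugate of $T^{-1}$. So in a container the limiting resolvents for $b$ and $-b$ are adjoint. The corresponding forms in (20) are then transposes of each other. Testing on linear functions gives the Onsager–Casimir relation $\mathsf D(-b)=\mathsf D(b)^{\mathsf T}$.

## Appendix A. Proofs of Lemmas 1–3

### A.1. Fronts

For a one-parameter family of trajectories, let $y=\delta q\cdot v^\perp$. Along a flight, $\ddot y=-b^2y$. At a reflection, up to a common sign,
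$$(y,\dot y)\mapsto(y,\dot y+ky),\qquad k=\frac{2e}{r\cos\varphi},\qquad e=1-br\sin\varphi .$$
This is the magnetic mirror equation; see [BK] for such billiards. Differentiating the definitions of $\alpha$ and $I$ gives
$$dI=-ey\pm r\cos\varphi\,\dot y,\qquad (1-2bI)\,d\alpha=e\dot y\pm b^2r\cos\varphi\,y . \tag{23}$$
The sign is $+$ after the reflection and $-$ before it.

Put $R=y/\dot y$. By (23), the cone corresponds to $0\le R\le2/k$. Along flights $\dot R=1+b^2R^2$. So for small $b$, a vector which starts in the cone keeps $0\le R\le C$. Moreover $|y|$ increases, and $|d\alpha|\asymp|\dot y|$. For small $b$ a flight also cannot return to the disc it has just left.

We need two facts about corners.

First, *of two consecutive flights, one has length at least $c$.* Otherwise, by (T1) and (T2), the particle meets discs $D',D,D'$ near one crossing point. Let $n,n'$ be the normals of $D,D'$ there, and let $v$ be the velocity after the first of these collisions. Up to small errors, $v\cdot n'\ge0$, and the next velocity has $n'$-component
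$$v\cdot n'+2|v\cdot n|\,n\cdot n'\ge c .$$
The inequality follows from (T1). So the third collision is impossible, even as a tangency. In particular, one step of $T$ contains at most $C$ reflections.

Second, *on arrival at a disc, including a tangential arrival,*
$$R+\cos\varphi\ge c. \tag{24}$$
Indeed, $R$ is at least the length of the last flight. Suppose that this flight is very short and the arrival is nearly tangential. By (T1), the preceding reflection has $\cos\varphi\ge c$. The flight before it has length at least $c$. Hence $1/R\le C$ just after that reflection, which proves (24).

### A.2. Proof of Lemma 1

One step is a bounded composition of changes of center and reflections.

Put $P=\sqrt{1-2bI}\,e^{i\alpha}$. Changing the center by a vector $\Delta$ gives
$$\alpha\mapsto\arg(P+b\Delta^\perp),\qquad I\mapsto I-\Delta\times P-\tfrac b2|\Delta|^2 .$$
This map preserves area and has bounded derivatives of each order. On graphs of bounded slope it has $J=1+O(b)$. It replaces a bound for $|w''|$ by $(1+C|b|)$ times that bound, plus $C$.

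At a reflection, let $w'$ be the incoming slope. By (23) and (24),
$$-w'\ge\sigma+cR\ge c .$$
The map $(\alpha,I)\mapsto(\alpha+\psi(I),I)$ has
$$J=1+\frac{2w'}\sigma\le-1-cR,\qquad \gamma=\frac1{w'+\sigma/2},\qquad \frac1J=\frac{\sigma\gamma}2 . \tag{25}$$
The outgoing slope lies in $[\sigma/2,\sigma]$. The outgoing curve has length at most $\int\psi'\,dI=2\pi$. Its second derivative is bounded by
$$|w''|/|J|^3+8|\psi''|/\psi'^3\le|w''|/|J|^3+C .$$

On arrival at a scatterer, $R\ge\kappa$. So for small $b$ the whole step has $|J|\ge\Lambda>1$, and it preserves the bound $|w''|\le C_0$ if $C_0$ is large.

Along an incoming curve, $I$ is monotone and Lipschitz. Hence the variation of $\varphi$ is at most $C$ times the square root of the length. Under composition,
$$J=J_1J_2,\qquad \gamma=\gamma_1+\gamma_2/J_1^2 . \tag{26}$$
Together with (25), these facts prove (b) and the bound on $\gamma$.

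A tangency is given by an equation $I=\mathrm{const}$ in the coordinates of the target disc. Hitting a corner is given by $I=0$ in coordinates centered at the corner. In both cases $|w'|\ge c$ at the singular point, by (24) for tangencies and by (T2) for corners. Since $|w''|\le C$, singular points of a given type are $c$-separated on each intermediate curve. This bounds the number of pieces.

Nonsingular trajectories persist under perturbation, so the singular set is closed. The first singular event persists along the level curve just described. If that event is a tangency at a corner, the two level curves touch. On one side the tangency occurs before the corner, and on the other side the corner is reached without obstruction. One half of each level curve then forms the required curve.

Finally, the horizontal direction is proportional to $(0,1)-(1,w')/w'$. Pulling it back by (26) gives the bound on $\gamma'$ in (c). ∎

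### A.3. Proof of Lemma 2

The density of the image of a piece is $\rho/|J|$. So the one-step bound follows from Lemma 1.

Let $J_N$ be the expansion in $N$ steps. We claim that, for suitable $N$ and $\delta$, every curve with $|W|\le\delta$ satisfies
$$\sum_V\operatorname{Var}(\mathbf 1_V/|J_N|)\le\tfrac14, \tag{27}$$
where $V$ runs over the pieces for $T^N$. To deduce the lemma, divide the line into intervals $K$ of length $\delta$. Then use the product rule for variation and
$$\sup_K|\rho|\le\operatorname{Var}_K\rho+\delta^{-1}\int_K|\rho| .$$

We choose $N$, then $\epsilon$, then $\delta$. There are at most $C^N$ pieces, and the variations inside them tend to zero with $\delta$. It therefore suffices to make $\sum_V\sup_V|J_N|^{-1}$ small.

Follow the splitting one reflection at a time. Call an interval *regular* if, at one of its points, all reflections so far have $\cos\varphi\ge\epsilon$. By (25), the other pieces contribute at most $C^N\epsilon$. The regular intervals form a tree.

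Consider the regular children of one interval, whose trajectories leave a disc $D$. A transversal hit forces every nearby free trajectory to enter the same disc at almost the same time. So all regular children end at almost the same point.

Two of them cannot end on the same disc $D'$. To see this, consider the thin region swept out by all intermediate free trajectories from $D$ to $D'$. Since $y\ne0$, its boundary lies in the two extreme trajectories and two short arcs on $D$ and $D'$. A third disc misses the extreme trajectories and the arc on $D$. It also misses the arc on $D'$, since by (T1) it would otherwise contain an endpoint of that arc. It is too large to lie inside the region. Thus no singular point separates the two children, a contradiction.

Hence there are at most two regular children. If there are two, they end near a crossing point of two discs other than $D$. By (T2) the flight has length at least $0.9r$, where $r$ is the radius of $D$. After a reflection on $D$ we have $\dot y/y\ge2(1-|b|)/r$. So $|y|$ grows by a factor of at least $2.5$ during each such flight, except possibly the very first flight.

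Let $m(V)$ be the number of branchings leading to a regular piece $V$. Then $|J_N|\ge c\,2.5^{m(V)}$ on $V$, and also $|J_N|\ge\Lambda^N$. As $2.5^{4/5}>2$, we obtain
$$|J_N|^{-1}\le C\,2^{-m(V)}\Lambda^{-N/5}.$$
In a binary tree $\sum_V2^{-m(V)}\le1$. This proves (27). ∎

### A.4. Proof of Lemma 3

The curves $w_t=(1-t)w+t\tilde w$ are unstable. By Lemma 1(c), every singular point $(\alpha,t)$ can be continued within the singular set with $|d\alpha/dt|\le C\delta$. Since that set is closed, the continuation reaches $t=0$ or an end of the interval. So if $(\alpha',\alpha'')$ is a piece of $w_0$, the trapezoid
$$\alpha'+C\delta t<\alpha<\alpha''-C\delta t$$
contains no singular point.

In this trapezoid, follow the curves along which the $\alpha$-coordinate of the image is constant. By Lemma 1(a), they satisfy $d\alpha/dt=-\gamma\,\partial_tw_t$. Along them the image moves vertically with speed $|\partial_tw_t|/|J|\le\delta/\Lambda$.

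Trim each piece by $C\delta$ at both ends. What remains is matched with an interval of $\tilde w$. Corresponding points are $C\delta$ apart, and their images are at most $\delta/\Lambda$ apart. The discarded mass on both curves is at most $C\delta Z(\nu)$.

Let $h$ be the difference of the two image densities on a matched interval. Then $\operatorname{Var}h\le CZ(\nu)$. Pulling back to $w$ and $\tilde w$ shows that the integral of $h$ over any subinterval is $O(\delta Z(\nu))$. Dividing into intervals of length $\sqrt\delta$ gives $\|h\|_1\le C\sqrt\delta\,Z(\nu)$. Put these differences and the discarded parts into $\eta$. ∎

## Appendix B. Proof of Lemma 4

Fix $a$. Compose with Lipschitz approximations of the indicator of a half-line, and take a diagonal subsequence. We may then assume that $F=\mathbf 1_E$ and $0\le h_j\le1$.

Let $S_n\subset M_a$ be the singular set of $T^n$, for $n\in\mathbb Z$. It is semialgebraic in $(q,v)$, so it is a finite union of points and smooth arcs. We work in a fixed sub-annulus with compact closure in $M_a$, and constants may depend on this sub-annulus.

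### B.1. Two directional estimates

Let $J_n,\gamma_n$ be the coefficients of $DT^n$ along horizontal circles. The vector $e_n=(-\gamma_n,1)$ is mapped to $(0,1/J_n)$. By (26),
$$\gamma_n=\sum_{k<n}t_k,\qquad t_k=\gamma^{(k)}/J_k^2,$$
where $\gamma^{(k)}$ is the coefficient $\gamma$ on the $k$th image. Thus $|e_n-e_m|\le C\Lambda^{-m}$ for $n\ge m$.

The same computation can be made along any unstable curve. It shows that $e_n$ makes an angle at least $c$ with the entire cone. By Lemma 1(c), so do the tangents of $S_n$ for $n>0$.

On one horizontal circle, Lemma 2 bounds the sum of the suprema and variations of $1/|J_k|$ over all pieces. Therefore
$$\sum_{\text{pieces for }T^{k+1}}\big(\sup J_k^{-2}+\sup|t_k|+\operatorname{Var}t_k\big)\le C\Lambda^{-k}. \tag{28}$$

Let $\phi$ be smooth and supported away from $S_m$, and let $n=n_j>m$. Integrate $U^nh_j\,e_n\cdot\nabla\phi$ by parts on the components of the complement of $S_n$. There are three terms.

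- The derivative of $U^nh_j$ along $e_n$ is at most $\Lambda^{-n}|U^n\partial_Ih_j|$. Its integral tends to zero.
- The divergence of $e_n$ is $-\partial_\alpha\gamma_m$ plus a function whose $L^1$ norm is at most $C\Lambda^{-m}$, by (28).
- Consider a singular arc created at step $k+1$, with $k\ge m$. Its direction is $(-\gamma_k+O(J_k^{-2}),1)$. The flux of $e_n$ through it from either side, per unit of $I$, is at most $CJ_k^{-2}+\sum_{k\le i<n}|t_i|$. By (28), these fluxes have total mass at most $C\Lambda^{-m}$.

Passing to weak limits, we obtain a measure $\varkappa_m$ of mass at most $C\Lambda^{-m}$ such that
$$\Big|\int F\,e_m\cdot\nabla\phi\,d\mu\Big|\le C\Lambda^{-m}\|\nabla\phi\|_1+\int|\phi|\,|\partial_\alpha\gamma_m|\,d\mu+\int|\phi|\,d\varkappa_m . \tag{29}$$

Apply the same argument to $T^{-1}$. This is the return map for the field $-b$, in the coordinates $(\alpha-\psi(I)+\pi,\,-I)$. The vertical derivative of $h_j$ in these coordinates is at most $L_j(1+\psi')$. Its integral over the relevant annuli is at most $Cn^2L_j$, so the first term again vanishes in the limit.

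We get (29) for a field $e_{-m}$ and a measure $\varkappa_{-m}$, away from $S_{-m}$. The cone of $T$ is $\{d\alpha/dI\ge\psi'/2\}$, and that of $T^{-1}$ is $\{d\alpha/dI\le\psi'/2\}$. These two closed cones cover all directions. In particular, $e_m$ and $e_{-m}$ are uniformly transversal.

### B.2. The set $E$ has finite perimeter

Fix a compact set disjoint from $S_m\cup S_{-m}$. Let $Q$ be a square in it, of sufficiently small side $\ell$. Freeze the two fields at its center and put $\varkappa=\varkappa_m+\varkappa_{-m}$. For $\phi$ supported in $Q$, the two estimates give
$$\Big|\int F\,\nabla\phi\,d\mu\Big|\le C\Lambda^{-m}\|\nabla\phi\|_1+C\|\phi\|_\infty\big(\Lambda^{-m}\ell+\varkappa(Q)\big).$$

Let $F_Q$ be the average of $F$ over $Q$. By Bogovskiĭ's theorem [Ga, §III.3], $F-F_Q=\operatorname{div}Y$ for some $Y\in W_0^{1,4}(Q)$ with $\|\nabla Y\|_4\le C\|F-F_Q\|_4$. Then $\|\nabla Y\|_1\le C\ell^2$ and $\|Y\|_\infty\le C\ell$. Testing with the components of $Y$ gives
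$$F_Q(1-F_Q)\le C\Lambda^{-m}+C\varkappa(Q)/\ell . \tag{30}$$

Fix a large $m$. Approximate $E$ by the union of the squares of an $\ell$-grid in which its density is at least $1/2$. Each boundary edge of this union lies in a square $Q$ of side $3\ell$ with $1/18\le F_Q\le17/18$. By (30), $\varkappa(Q)\ge c\ell$.

So the approximating sets have perimeter at most $C$, independently of the compact set. By lower semicontinuity, $E$ has finite perimeter off $S_m\cup S_{-m}$. These finitely many arcs have finite length. Hence $E$ has finite perimeter in the whole sub-annulus.

### B.3. The perimeter vanishes

We use three standard facts [AFP]. The perimeter of $E$ is the length of its reduced boundary $\partial^*E$, at whose points $E$ blows up to a half-plane. Two rectifiable sets have the same tangent almost everywhere on their intersection. For a finite measure $\varkappa$, the set where $\limsup_{r\to0}\varkappa(B(x,r))/r>t$ has length at most $C\|\varkappa\|/t$.

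By the last fact and Borel–Cantelli, at almost every $x\in\partial^*E$ the upper density of $\varkappa_m$ is at most $\Lambda^{-m/2}$ for all large $m$.

Suppose that such an $x$ lies in no $S_m$, $m>0$. Apply (29) to $\phi((\cdot-x)/r)$, divide by $r$ and let $r\to0$. The normal $n_E(x)$ then satisfies
$$|e_m(x)\cdot n_E(x)|\le C\Lambda^{-m/2}$$
for large $m$. So the tangent at $x$ is $\lim e_m(x)$, which lies outside the cone of $T$. At almost every point of $\partial^*E\cap S_m$, the tangent is that of $S_m$, which also lies outside the cone.

By the same argument, the tangent lies almost everywhere outside the cone of $T^{-1}$. The two cones cover all directions, so $\partial^*E$ has zero length. The sub-annulus was arbitrary, and therefore $F$ is constant on $M_a$.

### B.4. Different scatterers

Extend $F$ to a flow-invariant function on $\mathcal Q\times S^1$. It is almost everywhere constant near any point whose forward or backward trajectory reaches a scatterer without a singular event.

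The remaining points form a closed, locally semialgebraic set. This set cannot contain a one-parameter family of trajectories. For such a family, $y$ would vanish at both singular events, whereas $|y|$ increases after a zero by Section A.1. Hence the set has dimension at most one, and it does not disconnect $\mathcal Q\times S^1$. It follows that $F$ is constant. ∎
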